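# Convex Hulls in Pinched Negative Curvature: Volume, Vertices and Total Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a $d$-dimensional Hadamard manifold with curvature between $-b^2$ and $-1$. For a finite measure $\mu$ on $X$, let $D_t(\mu)$ be the intersection of all closed convex sets whose complements have measure less than $t$. We prove that
$$\operatorname{vol}D_t(\mu)\le c(b)^d\,\omega_d\,\mu(X)/t,$$
where $\omega_d$ is the volume of the Euclidean unit ball. In particular, the convex hull of $N$ points has volume at most $c(b)^d\omega_dN$. This answers a question going back to Bowditch's 1994 paper. We also bound the volume of the convex hull of any closed submanifold by $c(b)^d$ times its total absolute curvature. The method is a version of Brudnyi's decomposition of a weighted dyadic tree into paths and rings.

## § 1. Introduction

**1.1.** Let $X$ be a complete simply connected Riemannian manifold of dimension $d\ge2$ with
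$$-b^2\le\sec\le-1. \tag{1.1}$$
We write $\operatorname{hull}(E)$ for the smallest closed convex set containing $E$. If $E$ includes points of the ideal boundary $\partial X$, the hull is taken in $X\cup\partial X$, and its volume is that of its part in $X$.

In Euclidean space, $d+1$ points can span an arbitrarily large volume. Two known results show that negative curvature prevents this. The first is valid under (1.1).

**Theorem 1** ([Bow], [Bor-98]). *The convex hull of $N$ points of $X$ has volume at most $CN^{2-\eta}$, where $C,\eta>0$ are independent of $N$ and of the points.*

Bowditch proved a polynomial bound, and the subquadratic exponent is due to Borbély. The second result, by Benjamini and Eldan, concerns constant curvature.

**Theorem 2** ([BE]). *The convex hull of $N$ points of the real hyperbolic space $\mathbb H^d$ has volume at most $CN$, with an absolute constant $C$.*

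Theorem 2 relies on the projective model, where hulls are ordinary polytopes. No such description exists in variable curvature, even in complex hyperbolic space, and the Gauss–Bonnet formula replaces it only in low dimensions. We know of no improvement of Theorem 1 for general $X$. Thus the following question, which goes back to [Bow], remains.

**Problem.** Under (1.1), does the volume of the convex hull of $N$ points grow at most linearly in $N$?

**1.2.** We give an affirmative answer in every dimension. Below, $c$ denotes constants that *depend only on $b$* and may change from line to line.

**Theorem 1.1.** *(a) If $E\subset X\cup\partial X$ consists of $N$ points, then*
$$\operatorname{vol}\operatorname{hull}(E)\le c^d\omega_dN. \tag{1.2}$$
*(b) If $d\ge3$ and $E\subset X$, the same bound holds for the $(d-1)$-dimensional measure of the boundary of $\operatorname{hull}(E)$.*

**Remark 1.2.** Since $\omega_d\le(2\pi e/d)^{d/2}$, the coefficient in (1.2) is bounded independently of the dimension. The estimate is sharp up to the value of $c$: in every $X$, and for every $N\ge\lceil e^{3bd}\rceil$, some $N$ points span a volume at least $c^{-d}\omega_dN$. See §5.2.

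The number of points is the zero-dimensional case of total curvature. Let $M$ be a nonempty smooth compact manifold without boundary, of dimension $0\le q\le d-1$, immersed in $X$. Its *total absolute curvature* is
$$\mathcal K(M):=\int|\det \mathrm{II}_\xi|,$$
where $\mathrm{II}_\xi$ is the shape operator and the integral is over the unit normal bundle. For $N$ points, $\mathcal K=d\omega_dN$. For a convex hypersurface, $\mathcal K$ is twice the integral of the Gauss–Kronecker curvature.

**Theorem 1.3.** *For every such $M$,*
$$\omega_d+\operatorname{vol}\operatorname{hull}(M)\le c^d\,\mathcal K(M). \tag{1.3}$$

**Remark 1.4.** (a) For convex hypersurfaces of $\mathbb H^d$, an inequality of this form with explicit constants is due to Borbély [Bor-03].

(b) Willmore and Saleemi [WS] asked whether the Euclidean Chern–Lashof bound $\mathcal K(M)\ge2d\omega_d$, for $q\geq1$, persists in Hadamard manifolds; see also [GS]. We do not settle that question. Under (1.1), however, (1.3) gives the bound up to a factor $c^d$. It gives the bound itself whenever $\operatorname{hull}(M)$ contains a ball of radius $2c$, with $c$ as in (1.3).

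**1.3.** To treat points and curvature together we work with a weight. Consider first the counting measure $\mu$ of a finite set $E$. A convex set contains $E$ exactly when its complement has measure less than $1$. This suggests the following notion.

**Definition 1.5.** For a finite Borel measure $\mu$ on $X$ and $t>0$, the *depth region* is
$$D_t(\mu):=\bigcap\{C:\ C\subset X\text{ closed and convex},\ \mu(X\setminus C)<t\}.$$

This set is closed and convex. In the model case, $D_1(\mu)=\operatorname{hull}(E)$. In $\mathbb H^d$ it is the analog of Tukey's half-space depth region.

Our approach comes from Brudnyi's work [Br] on piecewise polynomial approximation at the limiting Sobolev exponent, which extends [CDPX]. There, the dyadic cubes of weight at least $1/N$ form a tree of uncontrolled size. The tree is cut into $O(N)$ paths, each corresponding to a ring of weight less than $1/N$. The error on a ring does not depend on how many scales the ring spans.

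Here distance from a base point plays the role of scale. A ring of small weight forces the depth region to be exponentially thin along the corresponding path. Hence each path contributes a bounded volume, whatever its length.

**1.4.** Section 2 states the main theorem, and §3 collects the geometric tools. The main theorem is proved in §4 and the other results in §5. Appendix I constructs the convex sets that we use as barriers. Appendix II describes the selection of rings and paths.

Besides [Br], several ideas are borrowed. The picture of a hull as a thickened tree is Bowditch's. The barriers are a variant of Anderson's construction [A]. The ordering in Appendix II is that of Gonzalez [G], and the count there is akin to a lemma of Benjamini and Schramm [BS]. The contact argument in §5.4 is the Alexandrov–Bakelman–Pucci method, as used in [Ca] and [Bre].

## § 2. Statements of the Main Results

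Distance is denoted by $|xy|$, the metric tensor by $g$, and closed balls by $B(x,r)$. A set is *separated* if distinct points of it are at distance at least $1$.

A *geodesic* is a unit speed geodesic $\gamma:\mathbb R\to X$. It determines two functions on $X$: the distance $u(y)$ from $y$ to $\gamma$, and the parameter $\tau(y)$ of the point of $\gamma$ nearest to $y$. We set
$$A:=88(1+b)\ge176,\qquad m(u):=\log\coth\frac u2,\qquad m(0):=+\infty. \tag{2.1}$$
For $j\in\mathbb R$ and $0\le\varepsilon\le1$, define the *spindle*
$$S(\gamma,j,\varepsilon):=\{y:\ u(y)\le4A\varepsilon\, e^{-|\tau(y)-j|/A}\},\qquad S(\gamma,j):=S(\gamma,j,1).$$

**Theorem 2.1.** *Let $\mu$ be a finite Borel measure on $X$, and let $t>0$.*

*(a) The set $D_t(\mu)$ is covered by at most $64e^{23bd}\mu(X)/t$ spindles $S(\gamma,j)$.*

*(b) We have*
$$\operatorname{vol}D_t(\mu)\le c^d\omega_d\,\mu(X)/t. \tag{2.2}$$
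*For $d\ge3$, the same bound holds for $\mathcal H^{d-1}(\partial D_t(\mu))$.*

The next consequence extends a second theorem of [BE] to variable curvature.

**Theorem 2.2.** *Let $E\subset X$, and let $E_1$ be its closed unit neighborhood. Then*
$$\operatorname{vol}\operatorname{hull}(E_1)\le c^d\operatorname{vol}E_1.$$

**Remark 2.3.** In $\mathbb H^d$, Theorem 2 and the $\varepsilon$-net theorem for half-spaces give an estimate of the form (2.2) with an extra factor logarithmic in $\mu(X)/t$. So (2.2) improves on that argument even in constant curvature. We make no attempt to optimize the dependence on $b$.

## § 3. Barriers and Spindles

**3.1.** *Comparison estimates.* We use the following standard consequences of (1.1); see, e.g., [E]. Balls satisfy
$$\omega_dr^d\le\operatorname{vol}B(x,r)\le\omega_d\Big(\frac{\sinh br}b\Big)^d,\qquad \mathcal H^{d-1}(\partial B(x,r))\le d\omega_d\Big(\frac{\sinh br}b\Big)^{d-1}. \tag{3.1}$$
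Consequently,
$$\text{a separated subset of }B(x,r)\text{ has at most }e^{(r+1)bd}\text{ points}. \tag{3.2}$$
At distance $r$ from a point $z$,
$$\operatorname{Hess}|z\,\cdot\,|^2\le2(1+br)g,\qquad|\det d\exp_z|\le e^{brd}. \tag{3.3}$$
For a geodesic $\gamma$, the function $\tau$ is smooth, $u$ is smooth off $\gamma$, and
$$|\nabla\tau|\le\frac1{\cosh u},\qquad\operatorname{Hess}u\ge\tanh u\,(g-du\otimes du), \tag{3.4}$$
$$\cosh|y\gamma(s)|\ge\cosh u(y)\,\cosh(s-\tau(y)). \tag{3.5}$$
Since $u$ is $1$-Lipschitz, it follows that for $|yy'|\le1$,
$$e^{-1}\le\frac{\cosh u(y')}{\cosh u(y)}\le e,\qquad|\tau(y')-\tau(y)|\le\frac e{\cosh u(y)}. \tag{3.6}$$

The nearest point projection onto a nonempty closed convex set $C$ is $1$-Lipschitz. From every point outside the interior of $C$ there issues an *outer ray*. Along it the projection is constant and $\operatorname{dist}(\cdot,C)$ grows with unit speed.

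**3.2.** *Gromov products.* Fix $o\in X$ and put $|x|:=|ox|$. Let $x(s)$ be the point of the segment $[o,x]$ at distance $s$ from $o$. The product
$$(x|y):=\tfrac12(|x|+|y|-|xy|)$$
lies between $0$ and $\min\{|x|,|y|\}$. It is $1$-Lipschitz in each variable, and $(x(s)|y)\le(x|y)$. Since $X$ is a CAT$(-1)$ space,
$$(x|z)\ge\min\{(x|y),(y|z)\}-1. \tag{3.7}$$
In fact $\log2$ may replace $1$ here [NS].

Suppose $0\le s\le\min\{|x|,|y|\}$, $a\ge0$ and $(x|y)\ge s-a$. Applying (3.7) twice gives $(x(s)|y(s))\ge s-a-2$, that is,
$$|x(s)\,y(s)|\le2a+4. \tag{3.8}$$

**Lemma 3.1.** *Let $\gamma(0)=o$ and $\gamma(|w|)=w$. Let $\bar\tau(y)$ be the point of $[0,|w|]$ nearest to $\tau(y)$. Then $|(y|w)-\bar\tau(y)|\le1$ for all $y$.*

*Proof.* By (3.5) and the triangle inequality,
$$0\le u(y)+|s-\tau(y)|-|y\gamma(s)|\le\log4 .$$
Take $s=0$ and $s=|w|$. Then $(y|w)$ differs by at most $\log 2$ from $\frac12\big(|\tau|+|w|-\big||w|-\tau\big|\big)=\bar\tau$. ∎

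**3.3.** *Barriers.* The following statement is proved in Appendix I.

**Proposition 3.2.** *Let $\gamma$ be a geodesic, $s\in\mathbb R$, and*
$$\Theta(y):=|\tau(y)-s|+A\,m(u(y)). \tag{3.9}$$
*For every $\lambda\in\mathbb R$ there is a closed convex set $C$ with*
$$\{\Theta\ge\lambda+1\}\subset C\subset\{\Theta\ge\lambda\}.$$

**3.4.** *Spindles.* We need a membership test and a size estimate.

**Lemma 3.3.** *Let $0<\varepsilon\le1$ and $u(x)\le A$. If*
$$|\tau(x)-j|\le A\,m(u(x))+A\log\varepsilon+A+10,$$
*then $x\in S(\gamma,j,\varepsilon)$.*

*Proof.* Write $u=u(x)$. The hypothesis gives
$$\tanh(u/2)=e^{-m(u)}\le3\varepsilon e^{-|\tau(x)-j|/A}.$$
Now use $u\le(2+u)\tanh(u/2)$ and $3(2+A)\le4A$. ∎

**Lemma 3.4.** *We have $\operatorname{vol}S(\gamma,j,\varepsilon)\le c^d\omega_d\varepsilon^{d-1}$. If $d\ge3$ and $D$ is closed and convex, then $\mathcal H^{d-1}(\partial D\cap S(\gamma,j))\le c^d\omega_d$.*

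*Proof.* We may assume $\varepsilon>0$. Put $r_i:=4A\varepsilon e^{-i/A}$ for $i=0,1,\dots$. The part of the spindle where $i\le|\tau-j|\le i+1$ is covered by at most $2(1+1/r_i)\le c/r_i$ balls of radius $2r_i$ centered on $\gamma$. For $\sigma\ge2$, the $\sigma$-th powers of all these radii therefore sum to at most
$$c\,2^\sigma\sum_ir_i^{\sigma-1}\le c^\sigma\varepsilon^{\sigma-1}.$$
All radii are at most $8A$, so (3.1) with $\sigma=d$ gives the first claim.

Let $B$ be one of these balls, meeting $D$. Every point of $\partial D\cap B$ lies in $\partial(D\cap B)$. By following an outer ray, we see that it is the projection onto $D\cap B$ of a point of $\partial B$. Hence $\mathcal H^{d-1}(\partial D\cap B)\le\mathcal H^{d-1}(\partial B)$. Now take $\sigma=d-1$. ∎

## § 4. Proof of Theorem 2.1

If $\mu(X)<t$, then $D_t(\mu)$ is empty. We therefore assume $\mu(X)\ge t$.

**4.1.** *Rings and paths.* For $w\in X$ and $\alpha\le\beta$, define the *ring*
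$$R(w;\alpha,\beta):=\{y:\ \alpha\le(y|w)\le\beta\}.$$
In the Poincaré ball, it resembles the difference of two nested boxes of sizes $e^{-\alpha}$ and $e^{-\beta}$ resting on the boundary. The next two propositions are proved in Appendix II.

**Proposition 4.1.** *There is a nonempty separated set $P$ with $\operatorname{card}P\le\mu(X)/t$ such that*
$$\mu(R(w;\alpha,\beta))\ge t\quad\Longrightarrow\quad P\cap R(w;\alpha-4,\beta+4)\ne\emptyset .$$

Suppose $P$ is enumerated as $p_1,\dots,p_n$, and numbers $a_k\in[0,|p_k|]$ are given. Let $\gamma_k$ be a geodesic with $\gamma_k(0)=o$ and $\gamma_k(|p_k|)=p_k$. Define the *paths* and their *contact levels* by
$$\Gamma_k:=\gamma_k([a_k,|p_k|]),\qquad J_k:=\{\lfloor a_k\rfloor\}\cup\{\lfloor(p_i|p_k)\rfloor:\ (p_i|p_k)\ge a_k\}.$$
Taking $i=k$ shows that $\lfloor|p_k|\rfloor\in J_k$.

**Proposition 4.2.** *The enumeration and the numbers $a_k$ can be chosen so that the following hold.*

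*(a) For every $i$ and every $s\ge0$, there is $k$ with $a_k\le s$ such that either $k=i$ or $(p_k|p_i)>s$.*

*(b) A ball of radius $r$ meets at most $2e^{(3r+2)bd}$ of the paths.*

*(c) $\sum_k\operatorname{card}J_k\le64e^{23bd}\,n$.*

**4.2.** *The key step.* Call a geodesic $\gamma$ *heavy at $x$* if
$$\mu\{y:\ |\tau(y)-\tau(x)|\le A\,m(u(x))+2\}\ge t. \tag{4.1}$$
Every geodesic through $x$ is heavy at $x$, since $m(0)=\infty$.

**Proposition 4.3.** *(a) If every geodesic at distance $2$ from $x$ is heavy at $x$, then $\operatorname{dist}(x,\Gamma_k)\le A$ for some $k$.*

*(b) If $\operatorname{dist}(x,\Gamma_k)\le A$ and $\gamma_k$ is heavy at $x$, then $x\in S(\gamma_k,j)$ for some $j\in J_k$.*

*Proof.* Suppose that $\gamma$ is heavy at $x\notin\gamma$, with $\gamma(0)=o$ and $\gamma(|w|)=w$. By Lemma 3.1, the set in (4.1) lies in the ring
$$\{y:\ |(y|w)-(x|w)|\le A\,m(u(x))+4\}.$$
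Proposition 4.1 then supplies $p\in P$ with
$$|(p|w)-(x|w)|\le A\,m(u(x))+8. \tag{4.2}$$

(a) We first find $i$ such that
$$(x|p_i)\ge|x|-A/3-12. \tag{4.3}$$
If $|x|\le2$, any $i$ will do. Otherwise, turn a geodesic through $o$ from the direction of $x$ to a perpendicular direction. Its distance from $x$ varies continuously from $0$ to $|x|$. So there is $\gamma$ with $\gamma(0)=o$ and $u(x)=2$, and we orient it so that $\tau(x)\ge0$.

Put $w:=\gamma(\tau(x))$. Then $|xw|=2$, and so $(x|w)\ge|x|-2$. Since $m(2)<1/3$, (4.2) gives $p_i$ with $(p_i|w)\ge|x|-A/3-10$. Replacing $w$ by $x$ costs at most $2$, which proves (4.3).

Choose $k$ by Proposition 4.2(a) with $s=|x|$, and put $\rho:=A/3+13$. By (3.7), the number $\sigma:=(x|p_k)$ satisfies $|x|-\rho\le\sigma\le|x|$. By (3.8), $|x\,p_k(\sigma)|\le\rho+4$. Also $a_k\le|x|\le\sigma+\rho$, so $p_k(\sigma)$ is within $\rho$ of $\Gamma_k$. Hence $\operatorname{dist}(x,\Gamma_k)\le2\rho+4\le A$.

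(b) Let $u,\tau$ refer to $\gamma_k$. We may assume $x\notin\gamma_k$. We have $u(x)\le A$, and $\tau(x)$ is within $A$ of $[a_k,|p_k|]$. By Lemma 3.1, $|(x|p_k)-\tau(x)|\le A+1$. Thus (4.2), with $w=p_k$, gives $p\in P$ such that
$$|(p|p_k)-\tau(x)|\le A\,m(u(x))+A+9.$$
Because $a_k-\tau(x)\le A$, this inequality remains true when $(p|p_k)$ is replaced by $\sigma:=\max\{(p|p_k),a_k\}$. Now $j:=\lfloor\sigma\rfloor$ belongs to $J_k$, and Lemma 3.3 applies with $\varepsilon=1$. ∎

**4.3.** *Conclusion.* Let $x\in D_t(\mu)$, and let $\gamma$ be a geodesic not containing $x$. Apply Proposition 3.2 with $s=\tau(x)$ and $\lambda=A\,m(u(x))+1$.

The resulting convex set $C$ omits $x$, so $\mu(X\setminus C)\ge t$. Its complement lies in $\{\Theta<\lambda+1\}$, and hence in the set appearing in (4.1). Thus every geodesic is heavy at $x$.

Proposition 4.3 now yields
$$D_t(\mu)\subset\bigcup_k\bigcup_{j\in J_k}S(\gamma_k,j).$$
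Part (a) of the theorem follows from Propositions 4.1 and 4.2(c). Part (b) then follows from Lemma 3.4. ∎

## § 5. Proofs of the Remaining Results

**5.1.** *Proof of Theorem 1.1.* For $E\subset X$, apply Theorem 2.1 to the counting measure of $E$ with $t=1$.

Suppose now that $E$ contains ideal points. Let $E^r$ consist of $o$, the points of $E\cap X$, and the points at distance $r$ from $o$ on the rays leading to $E\cap\partial X$. The sets $H_r:=\operatorname{hull}(E^r)$ increase with $r$. Their union $H$ therefore has volume at most $c^d\omega_d(N+1)$.

Geodesics depend continuously on their distinct endpoints in $X\cup\partial X$. So the closure of $H$ in $X\cup\partial X$ is convex, and it contains $E$. It remains to show that the closure $\bar H$ of $H$ in $X$ has the same volume as $H$.

Outer rays provide exterior balls of all radii at each boundary point of $\bar H$. By the Lebesgue density theorem, the boundary is a null set.

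Next, suppose $B(x,2\rho)\subset\bar H$ but $x\notin H$. Each $H_r$ misses a ball $B(z_r,\rho)$ with $|xz_r|=\rho$. If $z$ is an accumulation point of $z_r$ as $r\to\infty$, then $H$ misses $B(z,\rho/2)$. This is impossible, since $z\in\bar H$. Hence the interior of $\bar H$ lies in $H$. ∎

**5.2.** *Proof of the lower bound in Remark 1.2.* Let $F$ be a maximal separated subset of $B(z,2)$. By (3.2), it has at most $N_0:=\lceil e^{3bd}\rceil$ points.

We claim that $B(z,1)\subset\operatorname{hull}(F)$. If some $x\in B(z,1)$ lay outside the hull, we could move a unit distance from $x$ along its outer ray. This would give a point of $B(z,2)$ at distance greater than $1$ from $F$, contrary to maximality.

Repeating the construction for $\lfloor N/N_0\rfloor$ disjoint unit balls gives at most $N$ points spanning a volume at least $\omega_dN/(2N_0)$. ∎

**5.3.** *Proof of Theorem 2.2.* Assume $\operatorname{vol}E_1<\infty$, and let $F$ be a maximal separated subset of $E$. By (3.1), $\operatorname{card}F\le2^d\omega_d^{-1}\operatorname{vol}E_1$. Let $\mu$ be volume restricted to $U:=\bigcup_{p\in F}B(p,3)$. Then $\mu(X)\le c^d\operatorname{vol}E_1$.

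A closed convex set that omits a point $x\in E_1$ also misses a ball of radius $1/2$ inside $B(x,1)\subset U$. Hence $\operatorname{hull}(E_1)\subset D_t(\mu)$ for $t=2^{-d}\omega_d$. Now apply (2.2). ∎

**5.4.** *Curvature near a contact point.* For a Borel set $Y\subset X$, let $\nu(Y)$ be the integral of $|\det\mathrm{II}_\xi|$ over the unit normals of $M$ based in $Y$. Thus $\nu(X)=\mathcal K(M)$.

**Lemma 5.1.** *Suppose that $y_0\in M$ minimizes the function (3.9) on $M$, and that $u_0:=u(y_0)>0$. Then*
$$\nu(B(y_0,1))\ge c^{-d}\omega_d\tanh^{d-1}u_0 .$$

*Proof.* Put
$$\theta:=\tanh u_0,\qquad\eta:=\frac\theta{5(1+b)}\le\frac1{10},\qquad h:=\frac{\sinh u}{\cosh u_0}.$$
Then $h(y_0)=\theta$. By (3.4), $\operatorname{Hess}h\ge h\,g$ off $\gamma$.

First we show that $y_0$ nearly maximizes $h$ on $M\cap B(y_0,1)$. Let $y$ belong to this set, with $u(y)>u_0$. Minimality of $y_0$ and (3.6) give
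$$m(u_0)-m(u(y))\le \frac e{A\cosh u_0}.$$
Since $m'=-1/\sinh$, we obtain
$$\log\frac{h(y)}\theta=\int_{u_0}^{u(y)}\frac{\cosh r}{\sinh r}\,dr\le e\cosh u_0\,\big(m(u_0)-m(u(y))\big)<\frac8A .$$
As $e^{8/A}-1<1/(10(1+b))$, it follows that
$$h<\theta+\eta/2\quad\text{on }M\cap B(y_0,1). \tag{5.1}$$

For $z\in B(y_0,1/4)$, let $F_z:=h-\eta|z\,\cdot\,|^2$. We have $F_z(y_0)\ge\theta-\eta/16$. By (5.1), $F_z<\theta-\eta/16$ on $M\cap\partial B(y_0,1)$. So the maximum of $F_z$ on $M\cap B(y_0,1)$ is attained at a point $y$ of the open ball. There $|yz|\le5/4$ and $|h(y)-\theta|\le\eta/2$. In particular $y\notin\gamma$, and by (3.3),
$$\operatorname{Hess}F_z(y)\ge\big(\theta-\eta/2-2\eta(1+5b/4)\big)g\ge0. \tag{5.2}$$

The vector
$$\zeta:=\nabla F_z(y)=\nabla h(y)+2\eta\exp_y^{-1}z$$
is normal to $M$. We have $|\nabla h|=\cosh u/\cosh u_0$ and $|\cosh u-\cosh u_0|\le|\sinh u-\sinh u_0|$. Thus $|\nabla h(y)|$ is within $\eta/2$ of $1$, and
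$$\big||\zeta|-1\big|\le3\eta. \tag{5.3}$$

On the normal bundle of $M\setminus\gamma$ define
$$\Phi(y,\zeta):=\exp_y\frac{\zeta-\nabla h(y)}{2\eta}.$$
The pairs $(y,\zeta)$ obtained above form a compact set $\Omega$ with $\Phi(\Omega)=B(y_0,1/4)$.

To estimate the Jacobian, differentiate the identity $\zeta=\nabla F_z(y)$, where $z=\Phi(y,\zeta)$, along a curve in the normal bundle. With the convention $\langle\mathrm{II}_\zeta v,v\rangle=\langle\mathrm{II}(v,v),\zeta\rangle$, this gives
$$2\eta\,(d\exp_y)^{-1}\dot z=-\mathrm{II}_\zeta\,\dot y-\operatorname{Hess}F_z(\dot y)+\nabla^\perp\zeta .$$
The right side is block triangular in $(\dot y,\nabla^\perp\zeta)$. Let $L$ be the restriction of the form $\operatorname{Hess}F_z$ to $T_yM$. By (3.3),
$$|\operatorname{Jac}\Phi|\le(2\eta)^{-d}e^{2bd}\,|\det(\mathrm{II}_\zeta+L)|\quad\text{on }\Omega .$$
Here $\mathrm{II}_\zeta+L$ is the Hessian of $F_z|_M$ at a maximum point, and $L\ge0$ by (5.2). Hence $0\le-(\mathrm{II}_\zeta+L)\le-\mathrm{II}_\zeta$, and the last determinant is at most $|\det\mathrm{II}_\zeta|$.

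Apply the area formula, using (5.3) and polar coordinates in the normal spaces:
$$4^{-d}\omega_d\le(2\eta)^{-d}e^{2bd}\,\nu(B(y_0,1))\int_{1-3\eta}^{1+3\eta}\rho^{d-1}d\rho\le3e^{2bd}\eta^{1-d}\,\nu(B(y_0,1)).$$
This proves the lemma. ∎

**5.5.** *Proof of Theorem 1.3.* Let $\mu:=c^d\omega_d^{-1}\nu$, with $c$ from Lemma 5.1, and let $t:=\tanh^{d-1}(1/2)\ge3^{-d}$.

Take $x\in\operatorname{hull}(M)$ and a geodesic $\gamma$ not containing $x$. Let $y$ minimize $\Theta$ on $M$, with $s=\tau(x)$. The minimum is finite, since $M\not\subset\gamma$.

Apply Proposition 3.2 with $\lambda=\Theta(y)-1$. The resulting convex set contains $M$, and hence $x$. So $\Theta(y)\le\Theta(x)+1$. Together with Lemma 5.1, this gives
$$|\tau(y)-\tau(x)|+A\,m(u(y))\le A\,m(u(x))+1,\qquad\mu(B(y,1))\ge\tanh^{d-1}\frac{u(y)}2. \tag{5.4}$$

If $u(y)\ge1$, then (5.4) shows that $\gamma$ is heavy at $x$. This is always the case when $u(x)=2$, because $m(2)+1/A<m(1)$. In particular $\mu(X)\ge t$, which proves $\omega_d\le c^d\mathcal K(M)$.

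Construct the paths of §4.1 for $\mu$ and $t$. By Proposition 4.3(a), $\operatorname{dist}(x,\Gamma_k)\le A$ for some $k$. If $\gamma_k$ is heavy at $x$, then $x\in S(\gamma_k,j)$ for some $j\in J_k$. Otherwise (5.4) holds for $\gamma=\gamma_k$ with $u(y)<1$, and there are two cases.

*Case 1: $\tau(y)\notin[a_k,|p_k|]$.* Let $\sigma$ be the endpoint of this interval nearest to $\tau(y)$. Since $\tau(x)$ is within $A$ of the interval,
$$|\sigma-\tau(x)|\le|\tau(y)-\tau(x)|+A\le A\,m(u(x))+A+1.$$
By Lemma 3.3, again $x\in S(\gamma_k,j)$, with $j=\lfloor\sigma\rfloor\in J_k$.

*Case 2: $\tau(y)\in[a_k,|p_k|]$.* For integers $j$ with $\lfloor a_k\rfloor\le j\le|p_k|$, put
$$\varepsilon_{kj}:=\min\{1,\ \mu(B(\gamma_k(j),3))^{1/(d-1)}\}.$$
Take $j:=\lfloor\tau(y)\rfloor$. Then $B(y,1)\subset B(\gamma_k(j),3)$, so (5.4) gives $-m(u(y))\le\log\varepsilon_{kj}$. The first inequality in (5.4) and Lemma 3.3 now show that $x\in S(\gamma_k,j,\varepsilon_{kj})$.

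A point $z$ can lie in $B(\gamma_k(j),3)$ only if $\Gamma_k$ meets $B(z,4)$ and $|j-|z||\le3$. By Proposition 4.2(b),
$$\sum_{k,j}\varepsilon_{kj}^{d-1}\le14e^{14bd}\mu(X).$$
Summing the volumes of both families of spindles by Lemma 3.4, we obtain
$$\operatorname{vol}\operatorname{hull}(M)\le c^d\omega_d\Big(\frac{\mu(X)}t+\sum_{k,j}\varepsilon_{kj}^{d-1}\Big)\le c^d\,\mathcal K(M).\qquad∎$$

## Appendix I. Convex Barriers

We prove Proposition 3.2, and may take $s=0$. The second derivatives of $\tau$ are not available to us under (1.1) alone, so we first regularize $|\tau|$. Put
$$\varkappa(p):=\frac8{\cosh u(p)},\qquad\varphi(y):=\min_{p\in B(y,1)}\big\{|\tau(p)|+\varkappa(p)|py|^2\big\}.$$
The function $\varphi$ is continuous, and $|\tau|-1\le\varphi\le|\tau|$.

If $|py|=1$, then (3.6) and $8>e^2$ give $|\tau(p)|+\varkappa(p)>|\tau(y)|$. Hence every minimizing point $p$ satisfies
$$|py|<1,\qquad\varkappa(p)\le\frac{22}{\cosh u(y)}. \tag{I.1}$$

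Let $\Psi:=\varphi+A\,m(u)$. This is a continuous function with values in $(-\infty,+\infty]$, and $\Theta-1\le\Psi\le\Theta$. The closed set $C:=\{\Psi\ge\lambda\}$ therefore satisfies the required inclusions. It remains to prove that it is convex.

Suppose not. Then on some unit speed segment $\sigma$, the function $\Psi$ attains a finite minimum at an interior point $y=\sigma(0)$. In particular $u:=u(y)>0$. Choose a minimizing point $p$ for $\varphi(y)$, and set
$$F(r):=|\tau(p)|+\varkappa(p)|p\,\sigma(r)|^2+A\,m(u(\sigma(r))).$$
By (I.1), $F(r)\ge\Psi(\sigma(r))$ for small $|r|$, with equality at $r=0$. So the smooth function $F$ has a local minimum at $0$.

Put $\beta:=44/A=1/(2(1+b))\le1/4$, and let $\dot u$ be the derivative of $u\circ\sigma$ at $0$. Recall that
$$m'(u)=-\frac1{\sinh u},\qquad m''(u)=\frac{\cosh u}{\sinh^2u}.$$
The equation $F'(0)=0$ and (I.1) give $|\dot u|\le\beta\tanh u$. By (3.3) and (3.4),
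$$
\begin{aligned}
F''(0)&\le2(1+b)\varkappa(p)-\frac{A\tanh u}{\sinh u}(1-\dot u^2)+\frac{A\cosh u}{\sinh^2u}\,\dot u^2\\
&\le\frac A{\cosh u}\big((1+b)\beta-1+2\beta^2\big)<0 .
\end{aligned}
$$
This contradicts the local minimum. ∎

## Appendix II. Selection Algorithm

**II.1.** *Proof of Proposition 4.1.* To each point $v$ with integer $|v|$ associate the *box*
$$Q(v):=\{y:\ (y|v)\ge|v|-1\}.$$
It lies in $\{|y|\ge|v|-1\}$. So there is $j_0$ such that $\mu(Q(v))<t$ whenever $|v|\ge j_0$.

Go through the levels $j=j_0,j_0-1,\dots,0$. At level $j$, keep selecting points $v$ with $|v|=j$ as long as the part of $Q(v)$ not covered by previously selected boxes has measure at least $t$.

These uncovered parts are disjoint. The selected set $P_0$ thus has at most $\mu(X)/t$ points. It is nonempty because $Q(o)=X$. By construction, for every $v$ with integer $|v|$,
$$\mu\Big(Q(v)\setminus\bigcup_{p\in P_0,\ |p|\ge|v|}Q(p)\Big)<t. \tag{II.1}$$

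Let $R=R(w;\alpha,\beta)$ have measure at least $t$. We may assume $\alpha\ge0$, and then $\alpha\le|w|$ since $R$ is nonempty. Put $i:=\lfloor\alpha\rfloor$. By (3.7), $R\subset Q(w(i))$. Hence (II.1) provides $p\in P_0$ with $|p|\ge i$ and a point $y\in R\cap Q(p)$.

We have $(y|p)\ge|p|-1\ge i-1$, and also $(y|p)\ge(p|w)-1$. Two applications of (3.7) give
$$(p|w)\ge i-2>\alpha-3,\qquad\beta\ge(y|w)\ge(p|w)-2 .$$
Finally, let $P$ be a maximal separated subset of $P_0$. Replacing $p$ by a nearest point of $P$ changes $(p|w)$ by less than $1$. ∎

**II.2.** *Proof of Proposition 4.2.* Choose $p_1$ arbitrarily and put $a_1:=0$. Given $p_1,\dots,p_{k-1}$, let $p_k$ minimize $\max_{l<k}(p|p_l)$ among the remaining points $p$, and let $a_k$ be this minimum. Then
$$a_1\le a_2\le\dots\le a_n,\qquad a_k\le|p_k|,\qquad(p_k|p_l)\le a_k\ \text{ for }l<k. \tag{II.2}$$

(a) If $a_i\le s$, take $k=i$. Otherwise, let $l$ be the last index with $a_l\le s$, so that $i>l$. By the choice of $p_{l+1}$,
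$$\max_{k\le l}(p_i|p_k)\ge a_{l+1}>s .$$

(b) Suppose $\Gamma_k$ meets $B(z,r)$. Put $\ell:=|z|+r+1$ and $q_k:=\gamma_k(\min\{\ell,|p_k|\})$. Then $a_k\le\ell-1$ and $|zq_k|\le3r+1$.

The points $q_k$ with $|p_k|\le\ell$ belong to $P$, so they are separated. For two indices $l<k$ with $|p_l|,|p_k|>\ell$, we have
$$(q_k|q_l)\le(p_k|p_l)\le a_k\le\ell-1,$$
and hence $|q_kq_l|\ge2$. Apply (3.2) to each of these two families.

(c) Let $Z$ be the set of endpoints of the paths, so that $\operatorname{card}Z\le2n$. We claim that every $j\in J_k$ equals $\lfloor s\rfloor$ for some $s\in[a_k,|p_k|]$ with
$$\operatorname{dist}(\gamma_k(s),Z)\le7. \tag{II.3}$$

This is clear for $j=\lfloor a_k\rfloor$ and for $j=\lfloor|p_k|\rfloor$. In the remaining case, $j=\lfloor s\rfloor$ with $s=(p_i|p_k)\ge a_k$ and $i\ne k$. By (a), there is $l$ with $a_l\le s$ such that $l=i$ or $(p_l|p_i)>s$. Either alternative forces $l\ne k$ and, using (3.7) in the second, $(p_k|p_l)\ge s-1$.

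By (II.2), the index $k':=\max\{k,l\}$ satisfies $s-1\le a_{k'}\le s$. If $k'=k$, then $\gamma_k(s)$ is within $1$ of the endpoint $\gamma_k(a_k)$. If $k'=l$, then (3.8) gives $|\gamma_k(a_l)\,\gamma_l(a_l)|\le6$. So $\gamma_k(s)$ is within $7$ of the endpoint $\gamma_l(a_l)$. This proves (II.3).

For a fixed $z\in Z$, part (b) shows that at most $2e^{23bd}$ paths meet $B(z,7)$. On each of them, $\lfloor s\rfloor$ takes at most $16$ values within this ball. Therefore
$$\sum_k\operatorname{card}J_k\le2n\cdot2e^{23bd}\cdot16=64e^{23bd}\,n.\qquad∎$$
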